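\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}

\numberwithin{equation}{section}
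\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{example}[theorem]{\bf Example}

\begin{document}

\title[Hankel operators and a metal--insulator transition]{Positive Hankel operators, reflectionless potentials and a metal--insulator transition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct an explicit bijection between the bounded positive semi-definite Hankel operators on the half-line and the semibounded Schr\"odinger operators on the line that are reflectionless on $(0,\infty)$. Modulo its kernel, each Hankel operator is unitarily equivalent to the square root of the negative part of its Schr\"odinger operator. Dilations become an isospectral flow, and the linear system attached to this flow converts the Hankel eigenvalue equation into an ordinary differential equation. We use it to analyse a two-parameter family of almost periodic Hankel operators, a counterpart of the almost Mathieu operator. For every irrational frequency, the non-zero spectrum is a Cantor set, and we compute its logarithmic length. For almost every phase, it is purely absolutely continuous on one side of a critical line of parameters, purely singular continuous on this line, and singular on the other side. There Anderson localisation holds for almost every frequency.
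\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Positive Hankel operators}
We study integral operators
\[
(Hf)(t)=\int_0^\infty h(t+s)f(s)\dd s\quad\text{in }L^2(\bbR_+)
\]
that are bounded and positive semi-definite (\emph{positive}, for short). Their kernel functions are exactly the functions
\begin{equation}\label{eq:h}
h(t)=\int_{\bbR}\ee^{-t\ee^{-\eta}}\ee^{-\eta}\dd\Sigma(\eta),
\qquad \sup_{x\in\bbR}\Sigma((x-1,x+1))<\infty,
\end{equation}
where $\Sigma$ is a positive measure, uniquely determined by $h$; see \cite[Section~2]{PP}. Conjugating $H$ by a dilation of $\bbR_+$ translates $\Sigma$. We write $H^\perp$ for the restriction of $H$ to $(\Ker H)^\perp$.

\subsection{Hankel operators and reflectionless potentials}
It has been observed repeatedly \cite{Ho,Ya,PS,PP,Pu} that $H^\perp$ behaves like a Schr\"odinger operator
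\[
L=-\frac{\dd^2}{\dd x^2}+V(x)\quad\text{in }L^2(\bbR).
\]
Pastur and Pushnitski \cite[Section~1.4]{PP}, and again Pushnitski \cite{Pu}, point out that no reason for this is known. As the main technical obstacle, \cite{PP} names the lack of a differential equation for Hankel eigenfunctions. We address both points.

Let $V$ be real, locally integrable and in the limit point case at $\pm\infty$. For non-real $\lambda$, put $l_\pm(\lambda)=\psi_\pm'(0)/\psi_\pm(0)$, where $\psi_\pm$ solves $L\psi=\lambda\psi$ and is square integrable at $\pm\infty$. The \emph{Marchenko class} $\calM$ consists of those $L$ that are bounded below and reflectionless on $(0,\infty)$, that is, $l_+(\lambda+\ii0)=\overline{l_-(\lambda+\ii0)}$ for a.e.\ $\lambda>0$.

\begin{theorem}\label{thm:A}
Formulas \eqref{eq:M} and \eqref{eq:weyl} below, with $\xi=0$, define a bijection $H\mapsto L_H$ from the set of all bounded positive Hankel operators onto $\calM$. Moreover,
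\[
\boxed{H^\perp\ \text{ is unitarily equivalent to }\ \sqrt{-L_H}\ \text{ on }\Ran\chi_{(-\infty,0)}(L_H).}
\]
\end{theorem}

\begin{example}\label{ex:A}
The rank one operator with $\Sigma=2E\delta_\eta$ corresponds to the soliton $V(x)=-2E^2\sech^2(Ex-\eta/2)$. The Carleman operator, $h(t)=1/t$, corresponds to the constant potential $V=-\pi^2$.
\end{example}

Thus every unitarily invariant restriction on the spectra of Schr\"odinger operators passes to $H^\perp$. For instance, the bounds on spectral multiplicity that follow from \cite{MPT} (two in general, one for the singular part) are the classical bounds for $L$.

Dilations of $H$ act on $\calM$ as an isospectral flow. In Theorem~\ref{thm:ode} we show that along this flow the functions $l_\pm$ solve the Riccati equation of a $2\times2$ linear system, as they do along the KdV flow. The same system is satisfied by the solutions of the Hankel eigenvalue equation.

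\subsection{The almost Mathieu--Hankel operator}
Periodic and random Hankel operators are treated in \cite{PS,PP}, and the almost periodic case is proposed as an open direction in \cite[Section~11]{PP}. Our second main result concerns this case. For $\tau>0$ let
\begin{equation}\label{eq:phi}
\varphi_\tau(k)=\sum_{n\in\bbZ}\frac{\ee^{\ii nk}}{2\cosh(\tau n/2)}
=\frac\pi\tau\sum_{m\in\bbZ}\sech\frac\pi\tau(k-2\pi m),
\qquad
\ell(\tau)=\log\frac{\varphi_\tau(0)}{\varphi_\tau(\pi)}.
\end{equation}
Up to scaling, $\varphi_\tau$ is the Jacobi function $\operatorname{dn}$ with complementary modulus $\ee^{-\ell(\tau)}$; see \cite[Appendix~B]{PP}. In particular, $\ell$ is strictly decreasing. Given $\tau,\sigma>0$, a frequency $\alpha\in\bbR$ and a phase $\theta\in\bbR$, the \emph{almost Mathieu--Hankel operator} $H_\theta$ is defined by \eqref{eq:h} with
\begin{equation}\label{eq:model}
\Sigma_\theta=\sum_{n\in\bbZ}\varkappa_n\delta_{\tau n},\qquad \varkappa_n=\varphi_\sigma(\theta+n\alpha).
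\end{equation}
This is the Kronig--Penney--Hankel model of \cite{PP} with quasi-periodic couplings. We put
\[
\beta(\alpha)=\limsup_{q\to\infty}\ -\frac1q\log\dist(q\alpha,2\pi\bbZ).
\]
For Diophantine $\alpha$, and so for almost every $\alpha$, one has $\beta(\alpha)=0$.

\begin{theorem}\label{thm:B}
Let $\tau,\sigma>0$ and let $\alpha/2\pi$ be irrational. Then the spectrum $S$ of $H_\theta^\perp$ is a compact subset of $(0,\infty)$ independent of $\theta$, and the following holds.
\begin{enumerate}[\rm (i)]
\item $S$ is a Cantor set.
\item $\displaystyle\int_S\frac{\dd E}{E}=\abs{\ell(\tau)-\ell(\sigma)}$.
\item If $\tau<\sigma$, then $H_\theta^\perp$ is purely absolutely continuous (a.c.) for a.e.\ $\theta$. When $\beta(\alpha)>0$, this is true for every $\theta$.
\item If $\tau=\sigma$, then $H_\theta^\perp$ is purely singular continuous for a.e.\ $\theta$.
\item If $\tau>\sigma$, then $H_\theta^\perp$ has no a.c.\ spectrum for a.e.\ $\theta$. If also $\beta(\alpha)=0$, then for a.e.\ $\theta$ it has a complete set of eigenfunctions, each of which is $O(t^{-1/2}\ee^{-c\abs{\log t}})$ with $c>0$.
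\end{enumerate}
\end{theorem}

\begin{remark}
Let $\tau,\sigma\to\infty$ with $\lambda=\ee^{(\tau-\sigma)/2}$ fixed. In the matrix form of Section~\ref{sec:model}, the operator $\frac12\ee^{\tau/2}(4H_\theta^\perp-I)$ then converges in norm to the almost Mathieu operator $f_{n+1}+f_{n-1}+2\lambda\cos(\theta+n\alpha)f_n$. This explains the name. Theorem~\ref{thm:B} involves no asymptotic regime.
\end{remark}

\subsection{Earlier work}
The squares of a Hankel matrix and of its shift differ by a rank one operator. This underlies the inverse spectral theory of G\'erard and Grellier \cite{GG}, G\'erard and Pushnitski \cite{GP} and Liang and Treil \cite{LT}; see also \cite{PT}. Our identity \eqref{eq:K} is the same fact in other coordinates, and Lemmas~\ref{lma:cyc} and \ref{lma:bij} adapt ideas used in \cite{GP,LT} for matrices whose shift is also positive. The point of Theorem~\ref{thm:A} is that the resulting spectral data are those of Marchenko \cite{Ma,HMR}. Hankel operators also occur in inverse scattering, see e.g.\ \cite{GR}, but there the bound states give the exponents in $h$ and not the eigenvalues of $H$. The closest result to Theorem~\ref{thm:ode} is in \cite{Pu}, where a rank two commutation relation is used to show that the Hankel equation has at most two independent tempered solutions.

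We know of no earlier result on the spectral type of non-periodic almost periodic Hankel operators. For the almost Mathieu operator, the counterpart of Theorem~\ref{thm:B}(i) is the Ten Martini theorem of Avila and Jitomirskaya \cite{AJ}, and that of (ii) is the Aubry--Andr\'e formula \cite{AMS,La,JK,AK}. The counterparts of (iii)--(v) are in \cite{GJLS,Ji,AD}. For recent work on Cantor spectrum and on reducing infinite range operators to finite-dimensional dynamics, see \cite{GJY,LWYZ}. We borrow several methods from this theory: the formula of Chambers \cite{Ch} combined with continuity of the Lyapunov exponent \cite{BJ}, Kotani's argument \cite{Ko}, Jitomirskaya's interpolation method \cite{Ji}, and Aubry duality \cite{GJLS}.

Our proof of (i) and (ii) uses the four phases at which the operator has a reflection symmetry. For rational frequencies, this symmetry was exploited by Avron, van Mouche and Simon \cite{AMS}. Gorodetski and Kleptsyn \cite{GK} recently expressed the moments of Lebesgue measure on the almost Mathieu spectrum through traces attached to such phases. Gesztesy and Simon \cite{GS} used the spectral shift function to estimate the a.c.\ spectrum of that operator. The step that appears to be new is the duality identity for spectral shift functions in Theorem~\ref{thm:four}. It gives Cantor spectrum in a few lines, for all irrational frequencies at once.

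\subsection{The structure of the paper}
Sections~\ref{sec:corr} and \ref{sec:ode} deal with arbitrary bounded positive Hankel operators. Section~\ref{sec:model} sets up the model \eqref{eq:model}, and Section~\ref{sec:lyap} computes its Lyapunov exponent. Parts (i), (ii) of Theorem~\ref{thm:B} are proved in Section~\ref{sec:spec} and parts (iii)--(v) in Section~\ref{sec:type}.

\subsection{Notation}
We use the \emph{bilinear} pairing $(f,g)=\int fg\,\dd\Sigma$ and write $f\otimes g$ for the operator $(\cdot,g)f$. A dot denotes $\partial/\partial\xi$. A Herglotz function is a holomorphic map of the upper half-plane into itself. The positive constants $C,c$ may vary from line to line.

\section{The correspondence with Schr\"odinger operators}\label{sec:corr}

\subsection{The function $M$}
Consider the operator
\begin{equation}\label{eq:G}
(Gf)(\eta)=\int_\bbR\frac{f(\eta')\,\dd\Sigma(\eta')}{2\cosh\frac{\eta-\eta'}2}\quad\text{in }L^2(\Sigma).
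\end{equation}
It is bounded, positive, injective and unitarily equivalent to $H^\perp$ \cite[Section~7.3 and Lemma~7.4]{PP}. Fix $\xi\in\bbR$ and define a multiplication operator $B$ and a vector $w$ by
\begin{equation}\label{eq:Bw}
B(\eta)=\tanh\frac{\xi-\eta}2,\qquad w(\eta)=\frac1{\sqrt2}\sech\frac{\xi-\eta}2.
\end{equation}
Since $1-\tanh a\tanh b=\cosh(a-b)\sech a\sech b$, we have
\begin{equation}\label{eq:stein}
G-BGB=w\otimes w.
\end{equation}
Consequently,
\begin{equation}\label{eq:K}
G^2=K^2+u\otimes u,\qquad\text{where}\quad K=G^{1/2}BG^{1/2},\quad u=G^{1/2}w.
\end{equation}
Let $\rho$ be the spectral measure of $K$ for the vector $u$. We introduce the Herglotz functions
\begin{equation}\label{eq:M}
M(z)=z+\int\frac{\dd\rho(t)}{t-z},\qquad W(z)=M(z)-M(-z).
\end{equation}
Changing $\xi$ has the same effect on $M$ as dilating $H$.

\subsection{Two bijections}
\begin{proposition}[\cite{Ma}; {\cite[Theorem~4.1]{HMR}}]\label{prp:mar}
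With $M$ as in \eqref{eq:M}, the relation
\begin{equation}\label{eq:weyl}
l_\pm(-z^2)=M(\mp z),\qquad \Re z>0,\quad z\notin\bbR,
\end{equation}
is a bijection between the operators $L\in\calM$ and the finite positive compactly supported measures $\rho$ on $\bbR$.
\end{proposition}

\begin{lemma}\label{lma:cyc}
The vector $u$ is cyclic for $K$.
\end{lemma}
\begin{proof}
The orthogonal complement of the cyclic subspace reduces $K$. By \eqref{eq:K} it also reduces $G$, and $G=\abs K$ on it. If it is non-trivial, it contains some $f\ne0$ with $Kf=\pm Gf$. Then $G^{1/2}(I\mp B)G^{1/2}f=0$, although all three factors are injective.
\end{proof}

\begin{lemma}\label{lma:bij}
For fixed $\xi$, the map $\Sigma\mapsto\rho$ is a bijection from the measures in \eqref{eq:h} onto the finite positive compactly supported measures.
\end{lemma}
\begin{proof}
By Lemma~\ref{lma:cyc}, $\rho$ determines the pair $K,u$ up to unitary equivalence. This pair determines $G$, and then $B$ and $w$, because $G^{1/2}$ is injective with dense range. The spectral measure of $B$ for $w$ determines $\Sigma$. Hence the map is injective.

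Given $\rho\neq0$, let $K$ be multiplication by the variable in the real space $L^2(\rho)$, let $u=1$, and put $G=(K^2+u\otimes u)^{1/2}$. Since $u$ is cyclic, $G$ is injective. The square root is operator monotone, so $\abs K\le G$. Hence $K=G^{1/2}BG^{1/2}$ for a self-adjoint contraction $B$. From $G^{1/2}(G-BGB)G^{1/2}=u\otimes u$ we obtain \eqref{eq:stein} with $G^{1/2}w=u$.

If $Bf=\pm f$, then \eqref{eq:stein} gives first $f\perp w$ and then $BGf=\pm Gf$. Thus $\Ker(B\mp I)$ reduces $G$ and $K$ and is orthogonal to $u$, so it is trivial. It follows that $B^n\to0$ strongly. Iterating \eqref{eq:stein}, we get
\[
G=\sum_{n\ge0}B^nw\otimes B^nw.
\]
As $G$ is injective, $w$ is cyclic for $B$. We may therefore realise $B$ and $w$ in the form \eqref{eq:Bw} with a locally finite measure $\Sigma$. Summing the geometric series gives \eqref{eq:G}. For an interval $I$ of length $2$ we have $c\Sigma(I)^2\le(G\chi_I,\chi_I)\le\norm G\Sigma(I)$, which is the bound in \eqref{eq:h}.
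\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Proposition~\ref{prp:mar} and Lemma~\ref{lma:bij} give the bijection. Put $u_1=u$, $u_2=-Ku$ and $\Gamma_{ij}=((G^2-z^2)^{-1}u_i,u_j)$. For $s=\pm z$, identity \eqref{eq:K} gives
\[
(G^2-z^2)(K-s)^{-1}u=M(s)u_1-u_2.
\]
Apply $(G^2-z^2)^{-1}$ and pair with $u_1$ and with $u_2$:
\[
M(s)\Gamma_{11}-\Gamma_{12}=M(s)-s,\qquad M(s)\Gamma_{12}-\Gamma_{22}=z^2-\norm u^2-sM(s).
\]
Solving these equations and using \eqref{eq:weyl}, we find
\begin{equation}\label{eq:Gamma}
\Gamma=\begin{pmatrix}1&0\\0&\norm u^2-z^2\end{pmatrix}-2z\,\mathsf M(-z^2),
\qquad
\mathsf M=\frac1{l_--l_+}\begin{pmatrix}1&\frac{l_-+l_+}2\\ \frac{l_-+l_+}2&l_-l_+\end{pmatrix}.
\end{equation}
Here $\mathsf M$ is the Weyl--Titchmarsh matrix of $L_H$. If $\Omega$ is its matrix measure, then $L_H$ is unitarily equivalent to multiplication by the variable in $L^2(\Omega)$. By Stieltjes inversion in \eqref{eq:Gamma}, the matrix spectral measure of $G^2$ for $u_1,u_2$ on $(0,\infty)$ is $2\sqrt t$ times the image of $\Omega$ under $\lambda\mapsto t=-\lambda$. The vectors $u_1,u_2$ generate $L^2(\Sigma)$ under $G^2$, by Lemma~\ref{lma:cyc} and \eqref{eq:K}. Since $\Ker G=\{0\}$, it follows that $G^2$ is unitarily equivalent to $-L_H$ on $\Ran\chi_{(-\infty,0)}(L_H)$. \qed

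\medskip
The first entry of \eqref{eq:Gamma} reads
\begin{equation}\label{eq:W}
\frac{2z}{W(z)}=1-\tfrac12((G-z)^{-1}w,w)-\tfrac12((G+z)^{-1}w,w).
\end{equation}
For the Carleman operator, $M$ is odd by symmetry, and the Fourier transform in \eqref{eq:W} gives $M(z)=\sqrt{z^2-\pi^2}$. For $\Sigma=2E\delta_\eta$, the measure $\rho$ is a mass $E^2\sech^2(\eta/2)$ at $-E\tanh(\eta/2)$. Comparing with the explicit Weyl solutions, one obtains Example~\ref{ex:A}.

\subsection{The spectral shift function}\label{sec:ssf}
Let $\mu$ be the spectral measure of $G$ for $w$. By \eqref{eq:W}, the measure of the Herglotz function $-1/W$ on $(0,\infty)$ is $\dd\mu(E)/4E$. Further, $W(z)/2z=1+((K^2-z^2)^{-1}u,u)$ is the perturbation determinant of the pair $K^2,G^2$. Hence
\[
\zeta(E)=\frac1\pi\arg W(E+\ii0)\in[0,1]
\]
is, for $E>0$, the spectral shift function of this pair at $E^2$. It vanishes for $E>\norm G$, and Krein's trace formula gives
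\begin{equation}\label{eq:krein}
\Tr(G^{2j}-K^{2j})=\int_0^\infty 2jE^{2j-1}\zeta(E)\dd E,\qquad j\ge1.
\end{equation}

\section{The Hankel equation as a differential equation}\label{sec:ode}

\subsection{The linear system}
Put $v=-BGw$. For $z\notin(-\infty,0]$, define a symmetric $2\times2$ matrix $\calH=\calH(\xi,z)$ through its quadratic form on $Y=(y_1,y_2)^\top$:
\begin{equation}\label{eq:ham}
2z\,Y^\top\calH Y=\bigl(z^2-z(w,w)-(Gw,w)\bigr)y_1^2-y_2^2+((G+z)^{-1}g,g),
\end{equation}
where $g=y_2w-y_1v$. Consider the traceless system
\begin{equation}\label{eq:ode}
\dot Y=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\calH(\xi,z)Y.
\end{equation}
Its coefficients are regular for all $z>0$, including the points of the spectrum, because $G\ge0$. We call $f$ \emph{tempered} if $\ee^{-\eps\abs\eta}f\in L^2(\Sigma)$ for all $\eps>0$.

\begin{theorem}\label{thm:ode}
\begin{enumerate}[\rm (i)]
\item For non-real $z$, both $m=M(z)$ and $m=M(-z)$ satisfy the Riccati equation of \eqref{eq:ode} for the ratio $m=y_2/y_1$:
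\[
\dot m=\calH_{11}+2\calH_{12}m+\calH_{22}m^2.
\]
\item If $E>0$ and $f$ is a tempered solution of $Gf=Ef$, then $y_1=(f,w)$, $y_2=(f,v)$ solves \eqref{eq:ode} with $z=E$. Moreover, $y_1(\xi)=\sqrt2Ef(\xi)$ for $\Sigma$-a.e.\ $\xi$.
\item The matrix $\Im\calH(\xi,z)$ is positive definite for $\Im z>0$, and $\partial_z\calH(\xi,E)$ is positive definite for $E>0$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:ode}}
From \eqref{eq:Bw} and \eqref{eq:stein} we obtain
\begin{gather}
2\dot B=I-B^2,\qquad 2\dot w=-Bw,\qquad 2\dot v=-Bv-(w,w)w,\label{eq:dots}\\
(BG)^2=G^2-w\otimes Gw,\qquad G^2B-BG^2=v\otimes w-w\otimes v.\label{eq:comm}
\end{gather}

(i) Let $s=\pm z$ and $\phi=(BG-s)^{-1}w$. The inverse exists because $BG$ and $K$ have the same non-zero spectrum. Then $m=M(s)=s+(Gw,\phi)$ and $BG\phi=s\phi+w$. By \eqref{eq:comm}, $(G^2-z^2)\phi=mw-v$, which is the vector $g$ for $Y=(1,m)^\top$. The operator $G(BG-s)^{-1}$ is symmetric for our pairing, so
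\begin{align*}
2\dot m&=4(G\phi,\dot w)-2(G\phi,\dot BG\phi)
=(BG\phi,BG\phi-2w)-(G^2\phi,\phi)\\
&=-(w,w)-(g,\phi).
\end{align*}
On the other hand, $(G\phi,g)=m(m-s)+(s\phi+w,Gw)=m^2-z^2+(Gw,w)$. Therefore
\[
((G+z)^{-1}g,g)=((G-z)\phi,g)=m^2-z^2+(Gw,w)-z(g,\phi).
\]
Substitution into \eqref{eq:ham} gives $Y^\top\calH Y=\dot m$.

(ii) By the Schur test, $\ee^{\eps\abs\eta}G\ee^{-\eps\abs\eta}\to G$ in norm as $\eps\to0$. So, for small $\eps$, the operators $G$, $B$ and $(G+E)^{-1}$ are bounded on the space $\ee^{-\eps\abs\eta}L^2(\Sigma)$. The vector $w$ is a smooth function of $\xi$ with values in this space. For $\psi$ in this space, \eqref{eq:comm} gives
\[
(f,B(E^2-G^2)\psi)=y_2(w,\psi)-y_1(v,\psi)=(g,\psi).
\]
Take $\psi=(G+E)^{-1}w$ and then $\psi=(G+E)^{-1}v$. Since $BGw=-v$ and $BGv=(Gw,w)w-G^2w$, we get
\begin{align*}
E(f,Bw)+y_2&=(g,(G+E)^{-1}w),\\
E(f,Bv)+(E^2-(Gw,w))y_1&=(g,(G+E)^{-1}v).
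\end{align*}
By \eqref{eq:dots}, these are the two equations \eqref{eq:ode}. Finally, $y_1(\xi)=\sqrt2(Gf)(\xi)$ by \eqref{eq:G}.

(iii) Let $Y\ne0$ be real and put $N=y_2^2+(Gw,w)y_1^2$. For real $\psi$, the Cauchy--Schwarz inequality and \eqref{eq:stein} give
\[
(g,\psi)^2=\bigl(y_2(w,\psi)+y_1(u,G^{1/2}B\psi)\bigr)^2\le N(G\psi,\psi).
\]
Let $\mu_g$ be the spectral measure of $G$ for $g$. Taking $\psi=(G+\eps)^{-1}g$ and $\eps\to0$, we find that $N_0=\int t^{-1}\dd\mu_g(t)\le N$. Now
\[
2Y^\top\calH Y=(z-(w,w))y_1^2-\frac{N-N_0}z-\int\frac{\dd\mu_g(t)}{t(t+z)}.
\]
Since $y_1^2+N>0$, this function has positive imaginary part for $\Im z>0$ and positive derivative for $z>0$. \qed

\medskip
We record that every solution of \eqref{eq:ode} satisfies
\begin{equation}\label{eq:green}
\partial_\xi\Im(\overline{y_1}y_2)=Y^*(\Im\calH)Y.
\end{equation}

\section{The almost Mathieu--Hankel operator: preliminaries}\label{sec:model}

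From now on $\Sigma=\Sigma_\theta$ is given by \eqref{eq:model}. Unless stated otherwise, $\alpha/2\pi$ is irrational.

\subsection{The matrix form}
By \eqref{eq:phi}, the function $\varphi_\tau$ is even, meromorphic and $2\pi$-periodic. Its poles are simple and form the set $\ii\tau/2+2\pi\bbZ+\ii\tau\bbZ$. Moreover,
\begin{equation}\label{eq:phiprop}
\varphi_\tau(k+\ii\tau)=-\varphi_\tau(k),\qquad \Re\varphi_\tau(k)>0\ \text{ for }\abs{\Im k}<\tau/2.
\end{equation}
We identify $L^2(\Sigma_\theta)$ with $\ell^2(\bbZ)$, equipped with the pairing $(f,g)=\sum f_ng_n\varkappa_n$. Then
\[
G_\theta=\Phi\varkappa,
\]
where $\Phi$ is the convolution operator with symbol $\varphi_\tau$ and $\varkappa$ is multiplication by $\varkappa_n$. This operator is boundedly invertible. We write $X(n,n')$ for the entries of a matrix $X$. For $\xi=\tau n$, the vector $w$ is a multiple of $G\delta_n$, so these vectors have dense span. The Combes--Thomas estimate \cite{AW} gives, uniformly in real $\theta$ and $\alpha$,
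\begin{equation}\label{eq:CT}
\abs{(G_\theta-z)^{-1}(n,n')}\le C\delta^{-1}\ee^{-c\delta\abs{n-n'}},\qquad \delta=\min\{1,\dist(z,\spec G_\theta)\}.
\end{equation}

The operator $\varkappa^{1/2}\Phi\varkappa^{1/2}$ is norm continuous in $\theta$, and replacing $\theta$ by $\theta+\alpha$ conjugates it by a shift. Hence $S=\spec G_\theta$ does not depend on $\theta$. Define the density of states measure by
\[
\nu(\Delta)=\frac1{2\pi}\int_0^{2\pi}\chi_\Delta(G_\theta)(0,0)\,\dd\theta.
\]
Then $\nu(\Delta)=0$ if and only if $\chi_\Delta(G_\theta)=0$ for a.e.\ $\theta$. In particular, $\supp\nu=S$.

\subsection{Duality}
A hat will mark the objects obtained by exchanging $\tau$ and $\sigma$. Let
\[
(U_{mn}f)_j=\ee^{\ii m(\theta+(j+n/2)\alpha)}f_{j+n},
\qquad
U_{mn}U_{m'n'}=\ee^{\ii\alpha(m'n-mn')/2}U_{m+m',n+n'}.
\]
The second formula makes the formal series $\sum x_{mn}U_{mn}$ with $x\in\ell^1(\bbZ^2)$ into an algebra, in which the linear map $U_{mn}\mapsto U_{nm}$ reverses products. This map sends
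\[
G=\sum_n\frac{U_{0n}}{2\cosh(\tau n/2)}\ \sum_m\frac{U_{m0}}{2\cosh(\sigma m/2)}
\]
to $\wh G$. Hence for every $j\ge0$ there is $x\in\ell^1(\bbZ^2)$, independent of $\theta$, such that
\begin{equation}\label{eq:dual}
G_\theta^{\,j}=\sum_{m,n}x_{mn}U_{mn},\qquad \wh G_\theta^{\,j}=\sum_{m,n}x_{nm}U_{mn}.
\end{equation}
The $j$th moments of $\nu$ and $\wh\nu$ are both equal to $x_{00}$. Thus $\wh\nu=\nu$ and $\wh S=S$.

\subsection{Transfer matrices}
Here $\alpha$ is any real number. Let $T_\theta(\xi,\xi';z)$ be the matrix that takes $Y(\xi')$ to $Y(\xi)$ for the solutions of \eqref{eq:ode}. It has determinant one. All the scalar and $2\times2$ matrix functions of $(\xi,\theta)$ introduced so far take the same value at $(\xi+\tau,\theta)$ and at $(\xi,\theta+\alpha)$. Therefore
\[
A_n(z,\theta):=T_\theta(\tau n,0;z)=A(z,\theta+(n-1)\alpha)\cdots A(z,\theta),\qquad A=A_1.
\]
The reflection $(\xi,\eta,\theta)\mapsto(-\xi,-\eta,-\theta)$ preserves $w$ and changes the sign of $v$. This gives
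\begin{equation}\label{eq:refl}
T_{-\theta}(-\xi,-\xi';z)=D\,T_\theta(\xi,\xi';z)\,D,\qquad D=\diag(1,-1).
\end{equation}

Now let $E>0$ and $\abs{\Im\theta}<\sigma/2$. By \eqref{eq:phiprop}, the real part of $\Phi+E\varkappa^{-1}$ is at least $\min\varphi_\tau>0$. So $G_\theta+E=(\Phi+E\varkappa^{-1})\varkappa$ has a locally uniformly bounded inverse, which is strongly continuous in $(E,\theta,\alpha)$. By \eqref{eq:ham}, $A(E,\theta)$ extends holomorphically to the strip $\abs{\Im\theta}<\sigma/2$, and the extension is jointly continuous in $(E,\theta,\alpha)$. We define the Lyapunov exponents
\[
\gamma(z,y)=\lim_{n\to\infty}\frac1{2\pi n}\int_0^{2\pi}\log\norm{A_n(z,\theta+\ii y)}\dd\theta,\qquad \gamma(z)=\gamma(z,0).
\]
Here either $y=0$ and $\Re z>0$, or $\abs y<\sigma/2$ and $z>0$. The limit is also the infimum over $n$.

We use two general facts. First, for irrational $\alpha/2\pi$ and every $\eps>0$, one has \cite{Fu}
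\begin{equation}\label{eq:furman}
\sup_{\theta\in\bbR}\norm{A_n(z,\theta+\ii y)}\le C_{\eps,z,y}\,\ee^{(\gamma(z,y)+\eps)n}.
\end{equation}
The second fact is the following.

\begin{proposition}[{\cite[Theorem~1.5]{AJS}}]\label{prp:AJS}
Let $2\pi$-periodic holomorphic matrix functions converge uniformly in a strip around $\bbR$. Let real frequencies converge to $\alpha$, where $\alpha/2\pi$ is irrational. Then the Lyapunov exponents of the corresponding cocycles converge to that of the limit.
\end{proposition}

\section{The Lyapunov exponent}\label{sec:lyap}

\subsection{The results}
\begin{theorem}\label{thm:lyap}
For all $E\in S$ and $0\le y<\sigma/2$,
\[
\gamma(E,y)=\max\Bigl\{0,\ y+\frac{\tau-\sigma}2\Bigr\}.
\]
\end{theorem}

\begin{theorem}\label{thm:kotani}
If $\tau\le\sigma$, then for all real $\xi$ and $\theta$ we have $\zeta=1/2$ a.e.\ on $S$.
\end{theorem}

\subsection{An elliptic Chambers formula}\label{sec:chambers}
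In this subsection $\alpha=2\pi p/q$ in lowest terms. On sequences with $f_{n+q}=\ee^{\ii qk}f_n$, the operator $G_\theta$ acts as a $q\times q$ matrix
\[
X(\theta,k)=\Phi(k)\diag\{\varphi_\sigma(\theta+n\alpha)\}_{n\bmod q}.
\]
Here $\Phi(k)$ is diagonal in the basis $\{\ee^{2\pi\ii jn/q}\}_{n \bmod q}$, with eigenvalues $\varphi_\tau(k+2\pi j/q)$. For real $\theta$, the spectrum of $G_\theta$ is the union of the spectra of $X(\theta,k)$ over real $k$. Let $\Psi$ be the meromorphic function on the plane defined by $\varphi_{q\tau}(k)=\Psi(2\cos k)$.

\begin{lemma}\label{lma:chambers}
There is a real analytic function $r$ on $(0,\infty)$ with the following properties. For real $\theta$ and $k$, a number $E>0$ is an eigenvalue of $X(\theta,k)$ if and only if
\begin{equation}\label{eq:ch1}
\varphi_{q\tau}(qk)\varphi_{q\sigma}(q\theta)=r(E),
\end{equation}
and in this case $\Tr A_q(E,\theta)=2\cos qk$. For all $E>0$ and $\abs{\Im\theta}<\sigma/2$,
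\begin{equation}\label{eq:ch2}
\Psi(\Tr A_q(E,\theta))\,\varphi_{q\sigma}(q\theta)=r(E).
\end{equation}
\end{lemma}
\begin{proof}
Consider $d(\lambda)=\det(I-\lambda X(\theta,k))$. Conjugating $X$ by the shift and by multiplication by $\ee^{2\pi\ii n/q}$, we see that $d$ is $2\pi/q$-periodic in both $\theta$ and $k$. As a function of $\theta$, it has at most simple poles, since only one column of $X$ is singular at a time. These poles lie in $\ii\sigma/2+(2\pi/q)\bbZ+\ii\sigma\bbZ$. By \eqref{eq:phiprop}, adding $\ii\sigma$ to $\theta$ replaces $d(\lambda)$ by $d(-\lambda)$.

So the even part of $d$ in $\lambda$ is an elliptic function of $\theta$ with at most one simple pole per period cell, and is therefore constant. Subtracting a multiple of $\varphi_{q\sigma}(q\theta)$ from the odd part leaves a bounded entire antiperiodic function, which is zero. The same reasoning applies to $k$. Hence
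\[
d(\lambda)=a_0(\lambda)-a_1(\lambda)\varphi_{q\tau}(qk)\varphi_{q\sigma}(q\theta)
\]
with an even polynomial $a_0$ and an odd polynomial $a_1$. For real $\theta,k$ the eigenvalues of $X$ are positive. Thus for $\lambda>0$ we have $d(-\lambda)>d(\lambda)$, and so $a_1(\lambda)>0$. This proves \eqref{eq:ch1} with $r(E)=a_0(1/E)/a_1(1/E)$.

By Theorem~\ref{thm:ode}(ii), an eigenvector of $X$ gives a non-zero solution of \eqref{eq:ode} with $Y(q\tau)=\ee^{\ii qk}Y(0)$. Hence $\Tr A_q=2\cos qk$. For each real $\theta$, this proves \eqref{eq:ch2} for uncountably many $E$. Analytic continuation, first in $E$ and then in $\theta$, completes the proof.
\end{proof}

Put $\eps_\tau=\ee^{-q\tau/2}$ and $\eps_\sigma=\ee^{-q\sigma/2}$. If $x=2\eps_\tau\cos k$, then $\eps_\tau\ee^{\abs{\Im k}}\le\abs x+\eps_\tau$. For large $q$, the Fourier series \eqref{eq:phi} therefore gives
\begin{equation}\label{eq:Psi}
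2\Psi(x/\eps_\tau)=1+2x+O(\abs x^2+\eps_\tau^2),\qquad \abs x\le1/4.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:lyap}}
Let $2\pi p/q\to\alpha$. The corresponding periodic operators at $\theta=0$ converge strongly to $G_0$, so their spectra contain points $E_q\to E$. By \eqref{eq:ch1}, $4r(E_q)=1+O(\eps_\tau+\eps_\sigma)$. Put $x(\theta)=\eps_\tau\Tr A_q(E_q,\theta)$, with $A_q$ taken at the rational frequency. Then $\abs{x(0)}\le2\eps_\tau$.

Let $\delta=\eps_\sigma\ee^{qy}$, which tends to zero. In the strip $\abs{\Im\theta}\le y$ we have $2\varphi_{q\sigma}(q\theta)=1+4\eps_\sigma\cos q\theta+O(\delta^2)$. By \eqref{eq:ch2} and \eqref{eq:Psi}, at the points of this strip where $\abs x\le1/4$,
\[
x+O(\abs x^2)=-2\eps_\sigma\cos q\theta+O(\eps_\tau+\eps_\sigma+\delta^2).
\]
So, for a small constant $c$, the inequality $\abs x\le c$ implies $\abs x\le C(\delta+\eps_\tau)$. By connectedness, the latter bound holds in the whole strip for large $q$. Therefore
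\[
\Tr A_q(E_q,\theta)=-2(\eps_\sigma/\eps_\tau)\cos q\theta+O\bigl(1+(\eps_\sigma+\delta^2)/\eps_\tau\bigr).
\]
If $y>0$, then uniformly on the line $\Im\theta=y$,
\[
\abs{\Tr A_q(E_q,\theta)}=(1+o(1))\ee^{q(y+(\tau-\sigma)/2)}+O(1).
\]
At the rational frequency, the Lyapunov exponent is $1/q$ times the mean logarithm of the spectral radius of $A_q$. It therefore tends to $\max\{0,y+(\tau-\sigma)/2\}$. Proposition~\ref{prp:AJS} gives the result for $y>0$, and then for $y=0$. \qed

\subsection{Proof of Theorem~\ref{thm:kotani}}
We adapt Kotani's argument. Write
\[
\bE F=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^\tau F(\xi,\theta)\,\dd\xi\,\dd\theta.
\]
Then $\bE\dot F=0$ for $C^1$ functions with $F(\xi+\tau,\theta)=F(\xi,\theta+\alpha)$. Let $z=E+\ii\eps$ with $E,\eps>0$, and put
\[
Y_\pm=(1,M(\pm z))^\top,\quad s_\pm=\pm\Im M(\pm z)\ge\eps,\quad \Lambda(z)=-\bE\{\calH_{12}+\calH_{22}M(z)\}.
\]

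\emph{Step 1: two identities.}
By Theorem~\ref{thm:ode}(i), the system \eqref{eq:ode} has solutions $y_\pm Y_\pm$ with non-vanishing scalar functions $y_\pm$. Their Wronskian $y_+y_-W$ is constant. So the mean growth rates $\bE\Re(\dot y_\pm/y_\pm)$ are $\pm\Re\Lambda$. By \eqref{eq:green},
\[
\partial_\xi\log(s_\pm\abs{y_\pm}^2)=\pm Y_\pm^*(\Im\calH)Y_\pm/s_\pm.
\]
For fixed $z$, the vectors $Y_\pm$ are bounded and uniformly linearly independent. It follows that
\begin{equation}\label{eq:k1}
\gamma(z)=\Re\Lambda(z)=\bE\{Y_\pm^*(\Im\calH)Y_\pm/2s_\pm\}.
\end{equation}
Let a prime denote $\partial_z$. The Riccati equation gives
\[
\partial_\xi(M'/W)=Y_+^\top\calH'Y_+/W+\calH_{22}M'.
\]
Averaging this and using $Y_-=Y_+-(0,W)^\top$, we get
\begin{equation}\label{eq:k2}
\Lambda'(z)=\bE\{Y_+^\top\calH'(z)Y_-/W\}.
\end{equation}

\emph{Step 2: two inequalities.}
Fix $E$ and let $\eps$ be small. By Theorem~\ref{thm:ode}(iii) and compactness, $\calH'(E)\ge c$ uniformly in $(\xi,\theta)$. Hence
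\[
a_\pm:=Y_\pm^*\calH'(E)Y_\pm/2s_\pm\ge c\abs{Y_\pm}^2/s_\pm\ge c.
\]
By \eqref{eq:k1}, $\bE a_\pm=(1+O(\eps))\gamma(z)/\eps$. Since $\abs W\ge s_+$, we get
\begin{equation}\label{eq:k3}
\bE\abs{W(z)}^{-1}\le C\gamma(z)/\eps.
\end{equation}
Next, $2\sqrt{s_+s_-}\le\Im W$. So \eqref{eq:k2} and the Cauchy--Schwarz inequality give
\[
\partial_\eps\gamma\le\abs{\Lambda'}\le(1+C\eps)\,\bE\{\tfrac12(a_++a_-)\sin\arg W\}.
\]
Consequently,
\begin{equation}\label{eq:k4}
c\,\bE\{1-\sin\arg W\}\le\gamma/\eps-\partial_\eps\gamma+C\gamma=-\eps\,\partial_\eps(\gamma/\eps)+C\gamma.
\end{equation}

\emph{Step 3: the limit $\eps\to0$.}
Consider the Borel set
\begin{equation}\label{eq:calE}
\calE=\{E\in S:\gamma(E+\ii\eps)=O(\eps)\text{ as }\eps\to0\}.
\end{equation}
The function $\gamma$ is subharmonic in $\Re z>0$. By \eqref{eq:k1}, its Riesz measure $\omega$ lies on the real axis. Since $\gamma=0$ on $S$, for $E\in S$ we have
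\[
\gamma(E+\ii\eps)=\frac12\int_{E/2}^{2E}\log\Bigl(1+\frac{\eps^2}{(t-E)^2}\Bigr)\dd\omega(t)+O(\eps).
\]
This is $O(\eps)$ whenever $\omega((E-h,E+h))=O(h)$, which is true for a.e.\ $E$. Hence $S\setminus\calE$ has Lebesgue measure zero.

For $E\in\calE$, the right-hand side of \eqref{eq:k4} has lower limit zero, since otherwise $\gamma/\eps$ would tend to infinity. By Fubini's theorem, for a.e.\ $(\xi,\theta)$ we have $\zeta=1/2$ a.e.\ on $S$. The traces \eqref{eq:krein} are continuous in $(\xi,\theta)$. Hence so is $\zeta$, in the weak-$*$ topology of $L^\infty(\bbR_+)$. The conclusion therefore holds for all $(\xi,\theta)$. \qed

\section{The geometry of the spectrum}\label{sec:spec}

\subsection{Duality of spectral shift functions}
The measure $\Sigma_\theta$ is symmetric about $\xi$ in the four cases
\[
(\xi,\theta)=(0,0),\quad(0,\pi),\quad(\tfrac\tau2,-\tfrac\alpha2),\quad(\tfrac\tau2,\pi-\tfrac\alpha2).
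\]
Let $\zeta_1,\dots,\zeta_4$ be the corresponding functions $\zeta$.

\begin{theorem}\label{thm:four}
For all $\tau,\sigma>0$, almost everywhere on $(0,\infty)$,
\[
\boxed{2\wh\zeta_1=\zeta_1+\zeta_2+\zeta_3+\zeta_4.}
\]
\end{theorem}

The reflection about $\xi$ acts on $\bbZ$ by $Rn=-n$ in the first two cases and by $Rn=1-n$ in the last two. We also write $R$ for the induced operator. For matrices whose entries decay exponentially away from the diagonal, put
\[
\Tr_RX=\sum_{n\in\bbZ}X(Rn,n).
\]
The double series for $\Tr_R(XX')$ converges absolutely. Rearranging it gives
\begin{equation}\label{eq:cyc}
\Tr_R(XX')=\Tr_R(RX'R\,X).
\end{equation}

\begin{lemma}\label{lma:trace}
In each of the four cases,
\[
\Tr_RG^{2j}=\int_0^\infty2jE^{2j-1}\zeta(E)\dd E,\qquad j\ge1.
\]
\end{lemma}
\begin{proof}
We have $RGR=G$, $RBR=-B$ and $Rw=w$. By \eqref{eq:cyc} with $X'=BG$, the number $\Tr_R(BG)^{2j}$ equals its negative and so vanishes. By \eqref{eq:comm}, the range of $X=G^{2j}-(BG)^{2j}$ lies in the span of the vectors $G^{2i}w$, $0\le i<j$. Hence $X$ has finite rank and $RX=X$. Therefore $\Tr_RG^{2j}=\Tr_RX=\Tr X$. Finally, $G^{1/2}XG^{-1/2}=G^{2j}-K^{2j}$, and \eqref{eq:krein} applies.
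\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
In the first two cases, $\Tr_RU_{mn}$ vanishes for odd $n$, and for even $n$ it equals $1$ and $(-1)^m$ respectively. In the last two cases it vanishes for even $n$, and for odd $n$ it equals $1$ and $(-1)^m$ respectively. Expand $G^{2j}$ as in \eqref{eq:dual}. The four values of $\Tr_RG^{2j}$ add up to
\[
2\sum_{m\text{ even}}\ \sum_nx_{mn}.
\]
By \eqref{eq:dual}, this is twice the value of $\Tr_R\wh G^{2j}$ in the first case. By Lemma~\ref{lma:trace}, the bounded compactly supported function $2\wh\zeta_1-\sum_i\zeta_i$ on $[0,\infty)$ is orthogonal to all odd powers of $E$. Hence it vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}(i)}
Since $\wh S=S$, we may assume $\tau\le\sigma$ here and in the next subsection. Theorems~\ref{thm:kotani} and \ref{thm:four} give
\begin{equation}\label{eq:onS}
\zeta_1=\tfrac12,\qquad\wh\zeta_1=1\qquad\text{a.e.\ on }S.
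\end{equation}
Suppose that $S$ contains an open interval $I$, and consider the dual operator at $(\xi,\theta)=(0,0)$. By \eqref{eq:onS} and the exponential representation of Herglotz functions, $\wh W$ continues analytically across $I$ with real values. By \eqref{eq:M}, $\wh\rho(I\cup(-I))=0$. Lemma~\ref{lma:cyc} now shows that $\abs{\wh K}$ has no spectrum in $I$. Since $\wh G^2$ is a rank one perturbation of $\wh K^2$, the spectrum of $\wh G$ has at most one point in $I$. This contradicts $I\subset\wh S$.

If $E$ were an isolated point of $S$, then $\nu(\{E\})>0$. By the ergodic theorem, $E$ would be an eigenvalue of infinite multiplicity for a.e.\ $\theta$. This is excluded by Theorem~\ref{thm:A}. \qed

\subsection{Proof of Theorem~\ref{thm:B}(ii)}
By \eqref{eq:W}, all the functions $\zeta_i$ and $\wh\zeta_i$ take values in $\{0,1\}$ a.e.\ on $(0,\infty)\setminus S$. There, by Theorem~\ref{thm:four}, $\zeta_1=1$ implies $\wh\zeta_1=1$. Exchanging $\tau$ and $\sigma$ gives the converse. Together with \eqref{eq:onS}, this shows that a.e.\ on $(0,\infty)$
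\begin{equation}\label{eq:chiS}
\chi_S=2(\wh\zeta_1-\zeta_1)=\zeta_2+\zeta_3+\zeta_4-\zeta_1.
\end{equation}
Let $Rn=-n$. By Lemma~\ref{lma:trace}, for every polynomial $P$,
\[
\int_S\frac{\dd}{\dd E}P(E^2)\,\dd E=2\Tr_RP(\wh G_0^2)-2\Tr_RP(G_0^2);
\]
the constant term of $P$ cancels. Let $P(\lambda)\to\frac12\log\lambda$ uniformly on a disc in the right half-plane whose interior contains $\spec G_0^2$. By Cauchy's formula and \eqref{eq:CT}, we obtain
\begin{equation}\label{eq:log}
\int_S\frac{\dd E}E=2\Tr_R\log\wh G_0-2\Tr_R\log G_0.
\end{equation}

The matrices $X_s=\Phi\varkappa^s$, $0\le s\le1$, commute with $R$. They satisfy \eqref{eq:CT} uniformly, and their spectra lie in a fixed compact subset of $(0,\infty)$. Differentiating Cauchy's formula and using \eqref{eq:cyc}, we find
\[
\partial_s\Tr_R\log X_s=\Tr_R(X_s^{-1}\partial_sX_s)=\Tr_R\log\varkappa=\log\varphi_\sigma(0).
\]
Also, $\Tr_R\log\Phi$ is the sum of the even Fourier coefficients of $\log\varphi_\tau$. Hence
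\[
2\Tr_R\log G_0=\log\varphi_\tau(0)+\log\varphi_\tau(\pi)+2\log\varphi_\sigma(0).
\]
So the right-hand side of \eqref{eq:log} is $\ell(\tau)-\ell(\sigma)$. \qed

\section{The spectral type}\label{sec:type}

\subsection{Proof of Theorem~\ref{thm:B}(v)}
Put $\gamma=(\tau-\sigma)/2>0$. By the generalised eigenfunction expansion \cite{AW}, the spectral measure of $G_\theta$ is carried by those $E\in S$ for which $G_\theta f=Ef$ has a polynomially bounded solution $f\ne0$. By Theorem~\ref{thm:ode}(ii), such an $f$ gives a polynomially bounded solution $Y\ne0$ of \eqref{eq:ode}. For fixed $E\in S$, Oseledets' theorem excludes this for a.e.\ $\theta$. By Fubini's theorem, there is no a.c.\ spectrum for a.e.\ $\theta$.

Now let $\beta(\alpha)=0$, and let $\theta$ belong to the full measure set of Lemma~\ref{lma:interp} in the Appendix. Let $E$, $f$ and $Y$ be as above, and write $Y_j=Y(\tau j)$. We show that $Y_k$ decays exponentially as $\abs k\to\infty$.

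\emph{Step 1: a large even function.}
Put $n=\lfloor\abs k/2\rfloor$ and $F(x)=T_x(\tau n,-\tau n;E)$. By \eqref{eq:refl}, $F(-x)=DF(x)^{-1}D$. Hence $\Tr F$, $F_{12}$ and $F_{21}$ are even functions of $x$. Since $\det F=1$,
\[
\norm F\le C(1+\abs{\Tr F}+\abs{F_{12}}+\abs{F_{21}}).
\]
Also $\sup_\bbR\norm F\ge\ee^{2n\gamma}$. So for large $n$, one of the three functions, call it $P$, satisfies $\sup_\bbR\abs P\ge c\,\ee^{2n\gamma}$. We write $P=\Tr(QF)$ with a constant matrix $Q$ of norm one.

\emph{Step 2: interpolation.}
Let
\begin{equation}\label{eq:J}
J_k=\{j\in\bbZ:\abs j\le3n/4\ \text{ or }\ \abs{j-k}\le3n/4\},\qquad N=\#J_k-1\ge3n-2.
\end{equation}
Fix $y=\sigma/4$ and $0<\eps<\min\{y/4,\gamma/100\}$. By Theorem~\ref{thm:lyap} and \eqref{eq:furman}, the $m$th Fourier coefficient of $P$ is at most $C\ee^{2n(\gamma+y+\eps)-\abs my}$ in modulus. Hence on $\bbR$ the function $P$ differs from a polynomial of degree at most $N$ in $\cos x$ by $O(\ee^{2n\gamma-ny/2})$. By Lemma~\ref{lma:interp}, there is $j\in J_k$ with
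\[
\abs{P(\theta+j\alpha)}\ge\ee^{2n\gamma-o(n)}.
\]

\emph{Step 3: decay.}
Choose $i\in\{0,k\}$ with $\abs{i-j}\le3n/4$, and write $T(a,b)=T_\theta(\tau a,\tau b;E)$. The matrix $Z=T(i,j-n)\,Q\,T(j+n,i)$ has trace $P(\theta+j\alpha)$. Let $\sharp$ denote the adjugate. Applying $Z+Z^\sharp=(\Tr Z)I$ to $Y_i$, we get
\[
P(\theta+j\alpha)Y_i=T(i,j-n)\,Q\,Y_{j+n}+T(i,j+n)\,Q^\sharp\,Y_{j-n}.
\]
By \eqref{eq:furman} and the polynomial bound on $Y$, for large $n$,
\[
\abs{Y_i}\le\ee^{-2n\gamma+7n(\gamma+\eps)/4+o(n)}\le\ee^{-n\gamma/5}.
\]
As $Y_0\ne0$, we must have $i=k$ for large $\abs k$.

Thus $f_k=y_1(\tau k)/(\sqrt2E)$ decays exponentially. So the spectral measure of $G_\theta$ is carried by its countably many eigenvalues. The corresponding eigenfunctions of $H_\theta$ are $\sum_k\varkappa_kf_k\ee^{-\tau k/2}\exp(-t\ee^{-\tau k})$, and they satisfy the stated bound. \qed

\subsection{Bloch solutions}
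\begin{lemma}\label{lma:bloch}
Let $k\in\bbR$ with $2k\notin\alpha\bbZ+2\pi\bbZ$, and let $\wh G_k\wh f=E\wh f$ with $0\ne\wh f\in\ell^2$. Then there is a square integrable $2\pi$-periodic matrix function $Z$, with constant non-zero determinant, such that for a.e.\ $\theta$
\begin{equation}\label{eq:red}
A(E,\theta)Z(\theta)=Z(\theta+\alpha)\diag(\ee^{\ii k},\ee^{-\ii k}).
\end{equation}
If $\wh f\in\ell^1$, then $Z$ is continuous.
\end{lemma}
\begin{proof}
The sequence $g=\wh\varkappa\wh f$ satisfies $\wh\varkappa\wh\Phi g=Eg$, where $\wh\varkappa_m=\varphi_\tau(k+m\alpha)$. Put
\[
f_n(\theta)=\ee^{\ii nk}\sum_mg_m\ee^{\ii m(\theta+n\alpha)}.
\]
For a.e.\ $\theta$, this sequence is polynomially bounded. The operators $\varkappa$ and $\Phi$, applied to $f$, act on $g$ as $\wh\Phi$ and $\wh\varkappa$ respectively. Hence $G_\theta f(\theta)=Ef(\theta)$.

Let $b(\theta)$ be the value at $\xi=0$ of the solution given by Theorem~\ref{thm:ode}(ii). Then $b$ is a non-zero element of $L^2$, it is continuous if $\wh f\in\ell^1$, and $A(E,\theta)b(\theta)=\ee^{\ii k}b(\theta+\alpha)$. As $A$ is real, $Z=(b,\overline b)$ satisfies \eqref{eq:red}. By ergodicity, $b\ne0$ a.e.\ and $\det Z$ is constant. If $\det Z=0$, then $\overline b=\psi b$ with $\abs\psi=1$ and $\psi(\theta+\alpha)=\ee^{2\ii k}\psi(\theta)$. Taking Fourier coefficients gives $2k\in\alpha\bbZ+2\pi\bbZ$, which was excluded.
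\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}(iv)}
Here $\wh G=G$, and $S$ has Lebesgue measure zero by part (ii). It remains to exclude eigenvalues. Let $E$ be an eigenvalue of $G_k$ with $2k\notin\alpha\bbZ+2\pi\bbZ$. Conjugating the cocycle $A(E+\ii\eps,\cdot)$ by the function $Z$ of Lemma~\ref{lma:bloch}, we get
\[
\gamma(E+\ii\eps)\le\frac1{2\pi}\int_0^{2\pi}\log\bigl(1+C\eps\norm{Z(\theta+\alpha)}\norm{Z(\theta)}\bigr)\dd\theta=O(\eps).
\]
So $E$ belongs to the set $\calE$ of \eqref{eq:calE}.

By \eqref{eq:k3}, the Herglotz function $-\bE\{1/W\}$ stays bounded as $z$ approaches any point of $\calE$ vertically. Hence the singular part of its measure does not charge $\calE$. Neither does the a.c.\ part, since $\calE\subset S$. By Section~\ref{sec:ssf}, $\bE\norm{\chi_\calE(G_\theta)w}^2=0$. Since $w$ is continuous in $\xi$, for a.e.\ $\theta$ we have $\chi_\calE(G_\theta)w=0$ for all $\xi\in\bbR$. Thus $\chi_\calE(G_\theta)=0$, and $G_\theta$ has no eigenvalues, for a.e.\ $\theta$. \qed

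\subsection{Proof of Theorem~\ref{thm:B}(iii) for $\beta(\alpha)=0$}
Let $\calB$ be the Borel set of those $E\in S$ for which $T_\theta(\xi,\xi';E)$ is bounded uniformly in $\theta,\xi,\xi'$. Apply the proof of part (v) to $\wh G$. By Lemma~\ref{lma:bloch}, the spectral measure of $\wh G_k$ is carried by $\calB$ for a.e.\ $k$. Since $\wh\nu=\nu$, the same is true of $G_\theta$ for a.e.\ $\theta$.

Let $E\in\calB$ and $z=E+\ii\eps$. By Gronwall's inequality, $\norm{T_\theta(\xi,\xi';z)}\le C$ for $\abs{\xi-\xi'}\le1/\eps$. Integrate \eqref{eq:green} over $(\xi-1/\eps,\xi)$ for the solution equal to $(1,M(z))^\top$ at $\xi$. For this solution $\Im(\overline{y_1}y_2)>0$ everywhere, and $\Im\calH\ge c\eps$. We obtain $\Im M(z)\ge c$. So $1/W(E+\ii\eps)$ is bounded as $\eps\to0$. Hence, for all $\xi$ and $\theta$, the singular part of the measure $\mu$ of Section~\ref{sec:ssf} does not charge $\calB$. Since the vectors $w$ have dense span, the proof is complete. \qed

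\subsection{Proof of Theorem~\ref{thm:B}(iii) for $\beta(\alpha)>0$}
We use the following result of Poltoratski and Remling.

\begin{proposition}[{\cite[Theorem~1.1(a)]{PR}}]
Let the boundary values of a Herglotz function be purely imaginary a.e.\ on a Borel set $S$. Then the singular part of its measure is carried by the points at which $S$ has Lebesgue density zero.
\end{proposition}

By Theorem~\ref{thm:kotani}, this applies to $-1/W$ for all $\xi$ and $\theta$. It therefore suffices to show that $S$ does not have density zero at any $E_*\in S$. Choose $\alpha'=2\pi p/q$ in lowest terms with $q\to\infty$ and $\abs{\alpha-\alpha'}\le\ee^{-cq}$. Below, a prime marks the objects with frequency $\alpha'$.

\emph{Step 1: a band close to $E_*$.}
Suppose that $\dist(E_*,\spec G'_\theta)\ge\delta$ for all real $\theta$, where $0<\delta\le1$. Let $X$ be the matrix whose $n$th column is $(G'_{n(\alpha-\alpha')}-E_*)^{-1}\delta_n$. The couplings of $G'_{n(\alpha-\alpha')}$ and of $G_0$ at a site $j$ differ by $O(\abs{j-n}\abs{\alpha-\alpha'})$. By \eqref{eq:CT} and the Schur test, $X$ is bounded and
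\[
\norm{(G_0-E_*)X-I}\le C\abs{\alpha-\alpha'}\delta^{-3}.
\]
Since $G_0-E_*$ is not surjective, $\delta\le C\abs{\alpha-\alpha'}^{1/3}$.

Hence there are a real $\theta_0$ and an ordered eigenvalue $E(k)$, $0\le k\le\pi/q$, of the matrix $X(\theta_0,k)$ of Section~\ref{sec:chambers}, whose range $I$ satisfies $\dist(E_*,I)\le\ee^{-cq}$. The function $E(k)$ is Lipschitz uniformly in $q$, so $\abs I\le C/q$.

\emph{Step 2: the band is long.}
Fix $\eps>0$. Since $\gamma(E_*)=0$, by \eqref{eq:furman} there is $n$ with $\sup_\theta\norm{A_n(E_*,\theta)}<\ee^{\eps n}$. This inequality persists under small changes of the energy and of the frequency. So $\norm{A'_q(z,\theta_0)}\le C_\eps\ee^{\eps q}$ for large $q$, in a complex neighbourhood of $E_*$ independent of $q$. By Lemma~\ref{lma:chambers}, $\Tr A'_q(\cdot,\theta_0)$ takes both values $\pm2$ on $I$. Cauchy's estimate gives $\abs I\ge c_\eps\ee^{-\eps q}$. Thus $\abs I\ge\ee^{-o(q)}$.

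\emph{Step 3: the function $\zeta'$ on the band.}
For real $k$ and $\theta$ we have $2\varphi_{q\tau}(qk)=1+4\eps_\tau\cos qk+O(\eps_\tau^2)$ and $2\varphi_{q\sigma}(q\theta)=1+O(\eps_\sigma)$. Suppose that
\[
1-\abs{\cos qk}\ge C(\eps_\tau+\eps_\sigma/\eps_\tau)
\]
with a large $C$. Then for every real $\theta$, equation \eqref{eq:ch1} with $E=E(k)$ has a real solution $k_1$ with $\abs{\cos qk_1}<1$. Hence $\abs{\Tr A_q'(E(k),\theta)}<2$. Since $\tau<\sigma$, this covers all of $I$ except a set of measure at most $\ee^{-cq}$.

At the frequency $\alpha'$, the vectors $(1,M(\pm z))^\top$ are eigenvectors of the transfer matrix from $\xi$ to $\xi+q\tau$, by Theorem~\ref{thm:ode}(i) and periodicity. As $z$ tends to one of the energies above, they tend to the two non-real, mutually conjugate eigenvectors of a real matrix. So $\zeta'=1/2$ at these energies, for all $\xi$ and $\theta$.

\emph{Step 4: return to the frequency $\alpha$.}
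Let $z=x+\ii c_0\abs I$, where $x$ is the centre of $I$ and $c_0$ is a small absolute constant. The number $\frac1\pi\arg W'(z)$ is the Poisson integral of $\zeta'$. By Steps 2 and 3, it is within $1/20$ of $1/2$ for large $q$. By \eqref{eq:W}, \eqref{eq:CT} and the resolvent identity, for $0\le\xi\le\tau$ and all real $\theta$,
\[
\abs{1/W(z)-1/W'(z)}\le C\abs{\alpha-\alpha'}\abs I^{-C}.
\]
Also $\abs{W'(z)}\le C/\abs I$ by \eqref{eq:M}. Hence $W'(z)/W(z)\to1$, and $\frac1\pi\arg W(z)$ is within $1/10$ of $1/2$ for large $q$.

Apply this to the four symmetric cases. The negative half-line contributes $o(1)$ to the Poisson integrals. By \eqref{eq:chiS}, the Poisson integral of $\chi_S$ at $z$ is therefore at least $1/2$ for large $q$. By Steps 1 and 2, $z\to E_*$ non-tangentially. So $S$ does not have density zero at $E_*$. The proof of Theorem~\ref{thm:B} is complete. \qed

\section{Conclusion and open questions}

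Positive Hankel operators and the potentials of Marchenko's class are two descriptions of the same spectral data. The spatial variable $\log t$ of the Hankel theory is the time of an isospectral flow on $\calM$, and \eqref{eq:ode} is the associated linear problem. For the almost Mathieu--Hankel operator, this leads to a phase transition exactly at $\tau=\sigma$.

We leave three questions open. For the almost Mathieu operator, all gaps allowed by gap labelling are open \cite{AYZ,BF}. Is the same true for $H_\theta$? For $\tau>\sigma$, does localisation persist whenever $\beta(\alpha)<(\tau-\sigma)/2$? For $\tau<\sigma$ and $\beta(\alpha)=0$, is $H_\theta^\perp$ purely a.c.\ for every phase?

\appendix
\section{An interpolation estimate}

\begin{lemma}\label{lma:interp}
Let $\beta(\alpha)=0$. For a.e.\ $\theta$ the following holds. If $J_k$ and $N$ are as in \eqref{eq:J} and $P(x)$ is a polynomial of degree at most $N$ in $\cos x$, then
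\[
\sup_\bbR\abs P\le\ee^{o(\abs k)}\max_{j\in J_k}\abs{P(\theta+j\alpha)},\qquad\abs k\to\infty,
\]
uniformly in $P$.
\end{lemma}
\begin{proof}
The even function $g(x)=\log\abs{1-\ee^{\ii x}}$ is upper semicontinuous and has mean zero. By equidistribution,
\begin{equation}\label{eq:app1}
\sup_x\sum_{j=1}^mg(x+j\alpha)\le o(m).
\end{equation}
Following Hardy and Littlewood \cite{HL}, we use Euler's identity of formal power series
\[
\sum_{m\ge0}\frac{t^m}{\prod_{j=1}^m(1-\ee^{\ii j\alpha})}=\exp\sum_{j\ge1}\frac{t^j}{j(1-\ee^{\ii j\alpha})}.
\]
As $\beta(\alpha)=0$, the right-hand side is holomorphic for $\abs t<1$. Together with \eqref{eq:app1}, this gives the first of the relations
\begin{equation}\label{eq:app2}
\sum_{j=1}^mg(j\alpha)=o(m),\qquad\sum_{j=0}^mg(2\theta\pm j\alpha)=o(m).
\end{equation}
The second holds for a.e.\ $\theta$, with all terms finite, by the ergodic theorem.

Put $\theta_j=\theta+j\alpha$. The nodes $\cos\theta_j$ are then distinct. The logarithm of the modulus of the Lagrange polynomial for the node $i\in J_k$, evaluated at $\cos x$, equals
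\[
\sum_{j\in J_k\setminus\{i\}}\bigl(g(\theta_j+x)+g(\theta_j-x)-g(2\theta+(i+j)\alpha)-g((j-i)\alpha)\bigr).
\]
The index set consists of at most three intervals contained in $[-2\abs k,2\abs k]$. By \eqref{eq:app1} and \eqref{eq:app2}, the sum is at most $o(\abs k)$, uniformly in $x$ and $i$. The Lagrange interpolation formula finishes the proof.
\end{proof}

\end{document}
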